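\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\KL}{\mathrm{KL}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Polynomial Freiman-Ruzsa and two-source extraction]{Polynomial Freiman-Ruzsa, power maps and low-error two-source extraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1985, Chor and Goldreich showed that the inner product extracts randomness, with exponentially small error, from two independent sources of min-entropy rate above $1/2$. A random function does so at every positive rate. Bourgain found an explicit function that works slightly below $1/2$, and Lewko lowered the rate to $4/9$. The explicit extractors known for very small entropy have only polynomially small error. In this paper, we construct explicit two-source extractors with exponentially small error and linear output length for every constant rate. The construction still works at min-entropy $n/(\log\log n)^{1/4}$, with error $2^{-n^{1-o(1)}}$. It outputs some coordinates of $(x+y)^k$ in a finite field, so it is also a sumset extractor. As in the work of Abbe, Sandon, Shashkov and Viazovska on Reed-Muller codes, the entropic Polynomial Freiman-Ruzsa theorem shows that only a subspace can stop the entropy of sums of evaluation vectors from growing. We exclude such subspaces by counting tangent spaces and by a {\it dilate localization lemma} for subspaces of a finite field.
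\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Extraction problem}

A random variable $X$ has \emph{min-entropy} at least $\kappa$ if $\pp(X=x)\le 2^{-\kappa}$ for every $x$. We call $X$ a \emph{source of rate $\delta$} on a finite set $\Omega$ if $\pp(X=x)\le|\Omega|^{-\delta}$ for every $x\in\Omega$. No fixed function produces a nearly unbiased bit from every source of rate $0.99$ on a large set. Chor and Goldreich \cite{CG} showed that the situation changes when two independent sources are available.

\begin{definition}[Extractors]
Distances are in total variation.
\begin{itemize}
\item A map $\Ext:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$ is a \textbf{two-source extractor} for min-entropy $\kappa$ with error $\varepsilon$ if, for all independent $X,Y$ of min-entropy at least $\kappa$, the output $\Ext(X,Y)$ is within $\varepsilon$ of a uniform variable $U$.
\item It is \textbf{strong} if moreover $(X,\Ext(X,Y))$ is within $\varepsilon$ of $(X,U)$, with $U$ independent of $X$, and likewise for $Y$.
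\item A map $E$ on a finite abelian group is a \textbf{sumset extractor} for rate $\delta$ with error $\varepsilon$ if $E(X+Y)$ is within $\varepsilon$ of uniform for all independent sources $X,Y$ of rate $\delta$.
\end{itemize}
\end{definition}

For every fixed $\delta>0$, a random function is a two-source extractor for min-entropy $\delta n$ with error $2^{-\Omega(n)}$. The problem is to achieve this with an \emph{explicit} function, that is, one computable in time polynomial in $n$. Small error matters in cryptography, where a bias of $n^{-O(1)}$ can be detected efficiently. For small constant $\delta$, even error $n^{-\omega(1)}$ with one output bit has been a well-known open problem; see \cite{BCDLT,Cha}. We solve the problem for every $\delta>0$, with error $2^{-\Omega(n)}$ and $\Omega(n)$ output bits.

\section{Power maps and the moment curve}

Let $q=p^r$ with $p$ prime. \emph{Unless stated otherwise, subspaces and dimensions are taken over $\F_p$.} Our extractor is
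\[(x,y)\longmapsto \pi\big((x+y)^k\big),\qquad x,y\in\F_q,\]
where $\pi:\F_q\to\F_p^{\ell}$ is a linear surjection. The parameters are chosen as follows.

\begin{definition}
Let $0<\delta\le1$. The tuple $(\delta,k,p,r)$ is \textbf{admissible} if $k$ is an integer, $p$ and $r$ are primes, and
\[k\ge 400/\delta,\qquad p\ge (k+1)^{6000k/\delta^2},\qquad r\ge 40/\delta .\]
\end{definition}

Thus $k$ and $p$ may be fixed in terms of $\delta$ while $r$ tends to infinity. Since $r$ is prime, the only proper subfield of $\F_q$ is $\F_p$. The constants are not optimized.

\begin{definition}
Let $V=\F_q^{k+1}$ and $N=\dim V=(k+1)r$. The \textbf{moment curve} is the map
\[\nu:\F_q\to V,\qquad \nu(x)=(1,x,x^2,\dots,x^k).\]
\end{definition}

The vector $\nu(x)$ lists the evaluations at $x$ of the monomials of degree at most $k$. If $f=\sum_j f_jx^j\in\F_q[x]$ has degree exactly $k<p$, then
\begin{equation}\label{eq:bilinear}
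f(x+y)=\beta_f(\nu(x),\nu(y)),\qquad \beta_f(v,w):=\sum_{i+j\le k}\binom{i+j}{i}f_{i+j}\,v_iw_j .
\end{equation}
The matrix of $\beta_f$ has zero entries for $i+j>k$ and nonzero entries for $i+j=k$. Hence $\beta_f$ is a nondegenerate $\F_q$-bilinear form. Such a form extracts from sources of rate above $1/2$ on $V$. The source $\nu(X)$ has rate only $\delta/(k+1)$, so we will study sums of independent copies of it.

\section{Main result}

Abbe, Sandon, Shashkov and Viazovska \cite{ASSV} prove that the layer entropies of Reed-Muller codes polarize by the following scheme. If adding an independent copy barely raises a conditional entropy, the entropic Freiman-Ruzsa theorem \cite{GGMT1,GGMT2} produces a subspace. An orbit localization lemma then shows that this subspace is nearly zero or nearly everything.

We apply this scheme to sums of points of the moment curve. The noise in \cite{ASSV} is invariant under a large group, and this invariance is what rules out intermediate subspaces. An arbitrary source has no symmetry, so here they must be ruled out by the geometry of the curve. Below, $\mu^{*M}$ is the $M$-fold convolution and $\|g\|_2^2=\sum_v|g(v)|^2$.

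\begin{theorem}\label{main}
There is an absolute integer constant $C\ge1$ such that the following holds for every admissible $(\delta,k,p,r)$.
\begin{enumerate}
\item {\bf (Subspace evasion)} A coset of a subspace of $V$ of dimension at most $0.9N$ contains $\nu(x)$ for at most $q^{\delta/2}$ elements $x\in\F_q$.
\item {\bf (Entropy growth)} There is a positive integer $M$, depending only on $\delta,k,p$, with $14M^2\le2^{Cp^4}$, such that for every source $X$ of rate $\delta$ on $\F_q$ the law $\mu$ of $\nu(X)$ satisfies
\[\|\mu^{*M}\|_2\le (M+1)\,|V|^{-0.4}.\]
\item {\bf (Cancellation on sumsets)} Let $f\in\F_q[x]$ have degree $k$, let $\psi$ be a nontrivial additive character of $\F_q$, and let $X,Y$ be independent sources of rate $\delta$. For all $\varphi_1,\varphi_2:\F_q\to\mathbb{C}$ bounded by $1$,
\[\big|\E\,\varphi_1(X)\varphi_2(Y)\,\psi(f(X+Y))\big|\le 2q^{-c_0},\qquad c_0=2^{-Cp^4}.\]
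In particular, for $\ell\le c_0r/2$, the map $z\mapsto\pi(z^k)$ is a sumset extractor for rate $\delta$ with error $q^{-c_0/2}$.
\end{enumerate}
\end{theorem}

For bit strings this gives the following.

\begin{theorem}[Low-error two-source extractors]\label{bits}
For every $0<\delta\le1$ there is
\[c(\delta)\ge 2^{-2^{O(\delta^{-3}\log(2/\delta))}}\]
such that, for all $n\ge c(\delta)^{-2}$, there is a strong two-source extractor
\[\Ext:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^{\lfloor c(\delta)n\rfloor}\]
for min-entropy $\delta n$ with error $2^{-c(\delta)n}$. It is computable in time $n^{O(1)}$, uniformly in $\delta$.

In particular, there is an explicit strong two-source extractor for min-entropy $n/(\log\log n)^{1/4}$ with $n^{1-o(1)}$ output bits and error $2^{-n^{1-o(1)}}$.
\end{theorem}

\begin{remark}
The degree in Theorem \ref{main} is optimal up to a constant factor. Write $\F_q=\F_p(\xi)$ and let $X,Y$ be uniform on the span of $1,\xi,\dots,\xi^{\lceil\delta r\rceil-1}$. If $k\le1/(2\delta)$, then $(X+Y)^k$ lies in a proper subspace, on which some nontrivial character equals $1$.
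\end{remark}

\subsection{Additive combinatorics result: dilate localization lemma}

The next lemma takes the place of the orbit localization lemma of \cite{ASSV}. It says that a bounded number of random dilates of a subspace nearly attain the Cauchy-Davenport bound.

\begin{lemma}\label{dilate}
Let $q=p^r$ with $p,r$ prime, and let $A,B$ be nonzero subspaces of $\F_q$. If $a_1,\dots,a_s$ are independent and uniform on $A$, then
\[\E\dim(a_1B+\dots+a_sB)\ \ge\ \min(r,\dim A+\dim B-1)-\frac{8r^2}{s\dim B}.\]
\end{lemma}

When $\dim B$ is proportional to $r$, the loss is $O(r/s)$. We need $s$ to be independent of $r$, because each dilate will add variables to a polynomial system whose B\'ezout number must stay below a small power of $q$.

\section{Related literature}

Several approaches to two-source extraction have been developed.
\begin{itemize}
\item {\it Spectral bounds:} the inner product and the Paley graph give exponentially small error at rates above $1/2$ \cite{CG}. Raz \cite{Raz} allows one source to have very small entropy, provided that the other has rate above $1/2$. The Paley graph conjecture would give exponentially small error at every constant rate. Theorem \ref{main}(3) is an estimate of the conjectured shape, with a polynomial phase in place of the quadratic character.

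\item {\it Encoding and incidence bounds:} Bourgain \cite{Bou} maps each source to a curve, shows that sums of a few independent points have rate above $1/2$, and concludes with H\"older's inequality. This gives a rate slightly below $1/2$. Lewko \cite{Lew} reached every rate above $4/9$, which is the smallest rate for which we know of an earlier explicit construction with exponentially small error. We keep Bourgain's outline, and the H\"older step in Section \ref{sec:three} is his.

\item {\it Combinatorial constructions:} Barak, Kindler, Shaltiel, Sudakov and Wigderson \cite{BKSSW} built two-source dispersers for every constant rate. Chattopadhyay and Zuckerman \cite{CZ} extract from polylogarithmic entropy with polynomially small error, and Li \cite{Li} from logarithmic entropy with constant error. Sumset extractors were introduced in \cite{CL}. For sums of two sources, \cite{CLiao,Li} reach comparable entropies with comparable errors. A conditional route to small error is given in \cite{BCDLT}.

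\item {\it Approximate duality:} the closest earlier work is by Ben-Sasson and Ron-Zewi \cite{BR}. Assuming the Polynomial Freiman-Ruzsa conjecture, which was then open, they showed that an inner product disperser over $\F_2$ of linear dimension is an extractor with exponentially small error at a slightly larger rate. To reach every constant rate, they needed affine extractors much stronger than the known ones. Our passage from part (1) of Theorem \ref{main} to part (3) is an entropic version of their principle over $\F_p$. The missing ingredient was an explicit encoding with the property in part (1).

\item {\it Evasive sets and webs:} Pudl\'ak and R\"odl \cite{PR} related subspace evasive sets to bipartite Ramsey graphs. The algebraic construction of Dvir and Lovett \cite{DL} is designed for subspaces of small dimension, whereas we need dimension $0.9N$. Our argument is modeled on the classical bound of Castelnuovo type for the rank of a web, which filters abelian relations by their order of vanishing at a point \cite{CGr}. Counting nonsingular solutions by B\'ezout's theorem is also a standard device; see \cite{Woo}. Lemma \ref{dilate} is a linear analogue of results of Bollob\'as, Leader and Tiba \cite{BLT} on sumsets.
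\end{itemize}

The proof has four ingredients: (1) a tangent space count, which shows that at almost every point the graded pieces of a subspace along the osculating flag of $\nu$ are linked by multiplication; (2) the dilate localization lemma, which forces these pieces to grow; (3) the entropic Freiman-Ruzsa theorem, applied to conditional laws as in \cite{ASSV}, which turns evasion into entropy growth; (4) H\"older's inequality, which turns entropy growth into cancellation.

\section{Set-up for the proof of Theorem \ref{main}}

\subsection{Entropy notation}
Random variables take finitely many values. Entropy $H$, mutual information $I$, relative entropy $\KL$ and $\log$ are taken in base $p$, so the uniform variable $U_\Gc$ on a subspace $\Gc$ has entropy $\dim\Gc$.

Fix a probability measure $\mu$ on $V$. For $X$ with values in the support of $\mu$ and any random variable $Z$, put
\[D(X\mid Z):=\E\log\frac1{\mu(X)}-H(X\mid Z).\]
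This is the average over $z$ of the relative entropy of the law of $(X\mid Z=z)$ with respect to $\mu$. Therefore
\begin{equation}\label{eq:D}
D(X\mid Z)\ge0,\qquad D(X\mid Z,Z')=D(X\mid Z)+I(X;Z'\mid Z).
\end{equation}

\begin{definition}
Let $0<\gamma\le1$. The measure $\mu$ is \textbf{$\gamma$-evasive} if $\mu(v+\Gc)\le p^{-\gamma N}$ for every $v\in V$ and every subspace $\Gc$ of dimension at most $0.9N$.
\end{definition}

Suppose that $\mu$ is $\gamma$-evasive and $\dim\Gc\le0.9N$. Let $\rho$ be a law on the support of $\mu$, and let bars denote images in $V/\Gc$. By data processing,
\begin{equation}\label{eq:evasive}
\KL(\rho\,\|\,\mu)+H(\bar\rho)\ \ge\ \KL(\bar\rho\,\|\,\bar\mu)+H(\bar\rho)=\sum_{w}\bar\rho(w)\log\frac1{\bar\mu(w)}\ \ge\ \gamma N .
\end{equation}

\subsection{Ruzsa distance and the Freiman-Ruzsa inequality}
The Ruzsa distance is $d(X,Y)=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. It is nonnegative.

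\begin{theorem}[Gowers, Green, Manners and Tao {\cite[Theorem 1.3]{GGMT2}}]\label{pfr}
There is a constant $1\le C_p=O(p^3)$ such that, for every $N$ and every $\F_p^N$-valued random variable $Y$, some subspace $\Gc$ satisfies $d(Y,U_\Gc)\le C_p\,d(Y,Y)$.
\end{theorem}

\begin{corollary}\label{pfrcor}
This subspace satisfies
\[H(Y\bmod\Gc)\le2C_p\,d(Y,Y),\qquad \dim\Gc\le H(Y)+2C_p\,d(Y,Y).\]
\end{corollary}

\begin{proof}
We have $2d(Y,U_\Gc)=2H(Y\bmod\Gc)+\dim\Gc-H(Y)$. The second bound is immediate, and the first follows from $H(Y)\le H(Y\bmod\Gc)+\dim\Gc$.
\end{proof}

\subsection{B\'ezout's inequality with tangent spaces}
We use B\'ezout's inequality in the following form \cite[Section I.7]{Har}. Let $\Gamma$ be an irreducible affine variety over $\overline{\F}_p$, and let $g$ be a polynomial of degree at most $e$ that does not vanish identically on $\Gamma$. Then the irreducible components of $\Gamma\cap\{g=0\}$ have dimension $\dim\Gamma-1$, and their degrees sum to at most $e\deg\Gamma$.

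\begin{lemma}\label{bezout}
Let $\mathcal Z\subseteq\F_p^L$ be the set of common zeros of finitely many polynomials over $\F_p$ of degree at most $e$, where $e\ge1$. For $z\in\mathcal Z$, let $t(z)$ be the dimension of the kernel of their Jacobian matrix at $z$. Then
\[\sum_{z\in\mathcal Z}p^{-t(z)}\le e^L .\]
\end{lemma}

\begin{proof}
Give an irreducible variety $\Gamma$ the weight $e^{\dim\Gamma}\deg\Gamma$. Replacing $\Gamma$ by the components of its intersection with a hypersurface of degree at most $e$ does not increase the total weight. Start from $\overline{\F}_p^{\,L}$ and impose the equations one at a time. This writes their zero set over $\overline{\F}_p$ as a union of irreducible varieties $\Gamma_i$ with $\sum_i\deg\Gamma_i\le e^L$.

The same argument, started from $\Gamma_i$ and applied to the equations $z_j^p=z_j$ with $p$ in place of $e$, gives $|\Gamma_i\cap\F_p^L|\le p^{\dim\Gamma_i}\deg\Gamma_i$. If $z\in\Gamma_i\cap\F_p^L$, the Jacobian matrix annihilates the tangent space of $\Gamma_i$ at $z$, so $t(z)\ge\dim\Gamma_i$. Hence the points of $\Gamma_i$ contribute at most $\deg\Gamma_i$ to the sum.
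\end{proof}

\section{Proof of Theorem \ref{main}}

The first subsection proves Lemma \ref{dilate} and then subspace evasion. The second proves entropy growth for every evasive measure and uses nothing else about the moment curve. The third deduces the character sum bound and Theorem \ref{bits}.

\subsection{Proof of Theorem \ref{main} (1)}

\subsubsection{The dilate localization lemma}
We need two facts from linear algebra. The first is the linear Cauchy-Davenport theorem of Hou, Leung and Xiang \cite{HLX}. The second is a version of an argument of Flanders \cite{Fla} that remains valid over small fields. We include both proofs. Write $\langle AB\rangle$ for the span of the products $ab$ with $a\in A$ and $b\in B$.

\begin{claim}\label{cd}
If $r$ is prime and $A,B$ are nonzero subspaces of $\F_q$, then
\[\dim\langle AB\rangle\ge\min(r,\dim A+\dim B-1).\]
\end{claim}

\begin{proof}
We induct on $\dim B$. The case $\dim B=1$ is clear, so let $\dim B\ge2$ and rescale so that $1\in B$. If $aB\subseteq A$ for every $a\in A$, then $A$ is a vector space over the field generated by $B$. That field is $\F_q$, so $A=\F_q$ and we are done.

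Otherwise take $a\in A$ with $aB\not\subseteq A$, and set $A'=A+aB$ and $B'=B\cap a^{-1}A$. Then $1\in B'\subsetneq B$, $\dim A'+\dim B'=\dim A+\dim B$, and $\langle A'B'\rangle\subseteq\langle AB\rangle$. Apply the induction hypothesis to $A',B'$.
\end{proof}

\begin{claim}\label{compress}
Let $\mathcal M$ be a linear space of linear maps $E\to F$ between finite-dimensional $\F_p$-spaces, and let $\rho$ be the largest rank in $\mathcal M$. There are subspaces $E_0\subseteq E$ of codimension at most $2\rho$ and $F_0\subseteq F$ of dimension at most $2\rho$ such that every map in $\mathcal M$ sends $E_0$ into $F_0$.
\end{claim}

\begin{proof}
We induct on $\rho$, the case $\rho=0$ being clear. Take $P_0\in\mathcal M$ of rank $\rho$ and bases in which $P_0=\left(\begin{smallmatrix}I_\rho&0\\0&0\end{smallmatrix}\right)$. For $P\in\mathcal M$, the lower right block of $P$ is the induced map $\ker P_0\to F/\operatorname{im}P_0$. Let $e$ be its rank, and choose an invertible $e\times e$ submatrix $Q$ of this block.

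Consider the submatrix of $P+\lambda P_0$ formed by the first $\rho$ rows and columns together with those of $Q$. Its determinant is a polynomial in $\lambda$ of degree $\rho$, with leading coefficient $\det Q\neq0$. At each $\lambda_0\in\F_p$ the submatrix has rank at most $\rho$, hence corank at least $e$, so the determinant is divisible by $(\lambda-\lambda_0)^e$. Thus $pe\le\rho$.

All the induced maps therefore have rank at most $\rho/2$. By induction they send a subspace $E_0$ of codimension at most $\rho$ in $\ker P_0$ into a subspace $F_0/\operatorname{im}P_0$ of dimension at most $\rho$. These $E_0$ and $F_0$ have the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dilate}]
As in the proof of orbit localization in \cite{ASSV}, we look at the expected increments of the partial sums $S_j=a_1B+\dots+a_jB$, with $S_0=0$. They add up to at most $r$, so for some $0\le j<s$,
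\[\E[\dim S_{j+1}-\dim S_j]\le r/s .\]

Condition on $S=S_j$. For $a\in A$, let $P_a:B\to\F_q/S$ be multiplication by $a$. These maps form a linear space, and $\operatorname{rank}P_a=\dim(S+aB)-\dim S$. Let $\rho=\rho(S)$ be the largest rank. Since $P_a=P_{a+a'}-P_{a'}$ for every $a'\in A$, the largest rank is at most twice the average rank. Hence $\E\rho\le2r/s$.

By Claim \ref{compress}, some $B_0\subseteq B$ of codimension at most $2\rho$ satisfies $\dim\langle AB_0\rangle\le\dim S+2\rho$. Put $R=\min(r,\dim A+\dim B-1)$. If $B_0\ne0$, Claim \ref{cd} gives $\dim S\ge R-4\rho$. If $B_0=0$, then $2\rho\ge\dim B$. In both cases
\[\dim S\ge R-\frac{4\rho r}{\dim B},\]
the right side being negative in the second case. Take expectations and use $S\subseteq S_s$.
\end{proof}

\subsubsection{The osculating flag}
Fix a subspace $W\subseteq V$. Since $p>k$, the derivatives $\nu(x),\nu'(x),\dots,\nu^{(k)}(x)$ form a triangular $\F_q$-basis of $V$ for every $x$. Let $O_h(x)$ be the $\F_q$-span of $\nu(x),\dots,\nu^{(h)}(x)$, with $O_{-1}(x)=0$. For $0\le h\le k$, define the subspace
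\[A_h(x):=\{a\in\F_q\mid a\,\nu^{(h)}(x)\in W+O_{h-1}(x)\}.\]
Taking the coefficient of $\nu^{(h)}(x)$ maps $W\cap O_h(x)$ onto $A_h(x)$, with kernel $W\cap O_{h-1}(x)$. Consequently
\begin{equation}\label{eq:graded}
\dim W=\sum_{h=0}^k\dim A_h(x)\qquad\text{for every }x\in\F_q .
\end{equation}

Fix an integer $s\ge1$. For $0\le h<k$, let
\[\tau_h(x):=\E\dim\{u\in\F_q\mid ua_1,\dots,ua_s\in A_{h+1}(x)\},\]
where $a_1,\dots,a_s$ are independent and uniform on $A_h(x)$. The next lemma shows that $\tau_h(x)$ is rarely small.

\begin{lemma}\label{tangent}
For $0\le h<k$,
\[\sum_{x\in\F_q}p^{-\tau_h(x)}\le(k+1)^{(sk+1)r}.\]
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the set of tuples $z=(x,(a_{ij})_{1\le i\le s,\,0\le j\le h})$ of elements of $\F_q$ such that
\[\sum_{j=0}^h a_{ij}\,\nu^{(j)}(x)\in W\qquad(1\le i\le s).\]
Write each unknown in a basis of $\F_q$ over $\F_p$, and describe $W$ by linear equations. Then $\mathcal Z$ is defined by polynomials over $\F_p$ of degree at most $k+1$ in at most $(sk+1)r$ variables.

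To compute the Jacobian matrix at $z$, substitute $x+\epsilon u$ and $a_{ij}+\epsilon b_{ij}$ with $\epsilon^2=0$. Its kernel consists of the tuples $(u,(b_{ij}))$ of elements of $\F_q$ such that
\[\sum_{j=0}^h b_{ij}\,\nu^{(j)}(x)+u\sum_{j=0}^h a_{ij}\,\nu^{(j+1)}(x)\in W\qquad(1\le i\le s).\]
Fix $u$ and $i$. As $(b_{ij})_j$ varies, the left side runs bijectively through the coset $ua_{ih}\nu^{(h+1)}(x)+O_h(x)$. So the $i$-th condition has a solution exactly when $ua_{ih}\in A_{h+1}(x)$, and it then has $|W\cap O_h(x)|$ solutions. Therefore
\[t(z)=s\dim(W\cap O_h(x))+\dim\{u\mid ua_{1h},\dots,ua_{sh}\in A_{h+1}(x)\}.\]

There are $|W\cap O_h(x)|^s$ points of $\mathcal Z$ with first coordinate $x$. For a uniformly chosen one, $a_{1h},\dots,a_{sh}$ are independent and uniform on $A_h(x)$. By Jensen's inequality, these points contribute at least $p^{-\tau_h(x)}$ to $\sum_z p^{-t(z)}$. Lemma \ref{bezout} finishes the proof.
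\end{proof}

\subsubsection{From tangent spaces to subspace evasion}
A coset as in part (1) lies in a subspace $W$ with $\dim W\le0.9N+1$. Take $s=\lceil1280/\delta\rceil$, and call $x$ \emph{exceptional} if $\tau_h(x)\le\delta r/4$ for some $0\le h<k$. By Lemma \ref{tangent}, the number of exceptional elements is at most
\[k\,(k+1)^{(sk+1)r}q^{\delta/4}\le(k+1)^{(sk+2)r}q^{\delta/4}\le q^{\delta/2}.\]
The last step uses $sk+2\le1500k/\delta$ and $(k+1)^{1500k/\delta}\le p^{\delta/4}$. It remains to show that every $x$ with $\nu(x)\in W$ is exceptional.

Suppose that some such $x$ is not, and write $A_h=A_h(x)$. We prove by induction on $h$ that
\begin{equation}\label{eq:growth}
A_h\neq0\qquad\text{and}\qquad\dim A_h\ge\min(0.95r,\ h\delta r/10).
\end{equation}
For $h=0$ this holds because $1\in A_0$. Assume it for some $h<k$. If $\dim A_{h+1}\ge0.95r$, there is nothing to prove. Otherwise let $B=A_{h+1}^\perp$, the orthogonal complement for the form $(u,v)\mapsto\Tr_{\F_q/\F_p}(uv)$. Then $\dim B=r-\dim A_{h+1}>r/20$, and
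\[\{u\mid ua_1,\dots,ua_s\in A_{h+1}\}=(a_1B+\dots+a_sB)^\perp .\]
Lemma \ref{dilate}, applied to $A_h$ and $B$, gives
\[\frac{\delta r}4<\tau_h(x)\le\max(0,\ \dim A_{h+1}-\dim A_h+1)+\frac{160r}{s}.\]
Since $160r/s\le\delta r/8$ and $\delta r\ge40$, we obtain
\[\dim A_{h+1}-\dim A_h>\delta r/8-1\ge\delta r/10 .\]
This proves \eqref{eq:growth}.

At most $11/\delta\le0.03(k+1)$ indices $h$ satisfy $h\delta/10<0.95$. By \eqref{eq:graded} and \eqref{eq:growth},
\[\dim W\ge0.95\cdot0.97\,N>0.9N+1,\]
as $N\ge400$. This contradiction proves Theorem \ref{main} (1). \qed

\subsection{Proof of Theorem \ref{main} (2): From subspace evasion to entropy growth}

\subsubsection{An entropy inequality for evasive measures}
An exponentially small error requires control of events of exponentially small probability. Conditioning on such an event makes independent variables dependent, so we prove an inequality for arbitrary pairs $(X,Y)$. The step that we iterate conditions two copies on their difference. It is one half of the polar transform \cite{Ari}, and it is also used in \cite{GGMT1}.

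\begin{theorem}\label{entropy}
Let $\mu$ be $\gamma$-evasive, and put $\theta=\frac\gamma5\,2^{-40C_p/\gamma}$. Let $X,Y$ be $V$-valued random variables, not necessarily independent. Suppose that $X$ lies in the support of $\mu$ and that $Y$ takes at most $p^{0.8N}$ values. Then
\[\max\big(D(X\mid Y),\,D(X\mid X+Y)\big)\ge\theta N .\]
\end{theorem}

\begin{proof}
We consider triples $(X,Y,T)$ in which $(X,Y)$ has the given law and $T$ is side information. The \emph{cost} of a triple is
\[\max\big(D(X\mid Y,T),\,D(X\mid X+Y,T)\big).\]
Let $\sigma_0$ be the cost when $T$ is constant. We must show that $\sigma_0\ge\theta N$. For a triple, let $d_{x,t}$ be the Ruzsa distance of $(Y\mid X=x,T=t)$ from itself, and let $\Delta=\E\,d_{X,T}$.

\textbf{Making $\Delta$ small.} Given $(X,T)$, let $Y_1,Y_2$ be conditionally independent copies of $Y$. Form the new triple $(X,Y_1,T^+)$, where $T^+=(T,Y_1-Y_2)$. By the chain rule,
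\begin{equation}\label{eq:drop}
H(Y_1\mid X,T^+)=2H(Y\mid X,T)-H(Y_1-Y_2\mid X,T)=H(Y\mid X,T)-\Delta .
\end{equation}

The cost at most doubles. To see this, let $(Z_1,Z_2)$ be either $(Y_1,Y_2)$ or $(X+Y_1,X+Y_2)$. Then $(Z_1,T^+)$ and $(Z_1,Z_2,T)$ determine each other. Given $(X,T)$, the variables $Z_1,Z_2$ are independent and identically distributed, so $I(X;Z_1,Z_2\mid T)\le2I(X;Z_1\mid T)$. By \eqref{eq:D},
\[D(X\mid Z_1,T^+)\le D(X\mid T)+2I(X;Z_1\mid T)\le2D(X\mid Z_1,T).\]

Put $\eta=\gamma/(40C_p)$ and iterate this step, starting from constant $T$. By \eqref{eq:drop}, the successive values of $\Delta$ sum to at most $N$. So after at most $1/\eta$ steps we reach a triple $(X,Y,T)$ with
\[\Delta\le\eta N\qquad\text{and cost}\qquad\sigma\le2^{1/\eta}\sigma_0 .\]

\textbf{Finding a subspace.} For each value $(x,t)$ of $(X,T)$, apply Corollary \ref{pfrcor} to $(Y\mid X=x,T=t)$, and call the resulting subspace $\Gc_{x,t}$. The subspace $\Gc_{X,T}$ might reveal too much about $X$, so we resample. Let $X'$ be a conditionally independent copy of $X$ given $(Y,T)$, and put $\Gc=\Gc_{X',T}$.

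The triple $(X',Y,T)$ has the same law as $(X,Y,T)$. Hence
\begin{equation}\label{eq:quot}
H(Y\bmod\Gc\mid X',T)\le2C_p\Delta\le\gamma N/20 .
\end{equation}
Every conditional law of $Y$ has entropy at most $0.8N$, so $\dim\Gc\le0.8N+2C_pd_{X',T}$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\pp(\dim\Gc>0.9N)\le20C_p\eta\le1/2 .
\end{equation}

\textbf{Using evasion.} Let $R=(X+Y,X',T)$, which determines $\Gc$. Given $R$, the classes $X\bmod\Gc$ and $Y\bmod\Gc$ determine each other. So \eqref{eq:quot} gives
\[H(X\bmod\Gc\mid R)\le\gamma N/20 .\]
By the construction of $X'$,
\[I(X;X'\mid X+Y,T)\le I(X,Y;X'\mid T)=I(Y;X'\mid T)=I(Y;X\mid T)\le\sigma .\]
By \eqref{eq:D}, it follows that $D(X\mid R)\le2\sigma$.

Now apply \eqref{eq:evasive} to the conditional law of $X$ at each value of $R$ for which $\dim\Gc\le0.9N$. At the other values, the left side of \eqref{eq:evasive} is nonnegative. Averaging and using \eqref{eq:markov},
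\[\gamma N/2\le D(X\mid R)+H(X\bmod\Gc\mid R)\le2\sigma+\gamma N/20 .\]
Thus $\sigma\ge\gamma N/5$, and $\sigma_0\ge2^{-1/\eta}\sigma\ge\theta N$.
\end{proof}

\subsubsection{From the entropy inequality to a convolution bound}

\begin{corollary}\label{contract}
Let $\mu$ and $\theta$ be as in Theorem \ref{entropy}. If $g:V\to[0,\infty)$ is supported on at most $p^{0.8N}$ points, then $\|\mu*g\|_2\le p^{-\theta N/2}\|g\|_2$.
\end{corollary}

\begin{proof}
We may assume that $\|g\|_2=1$. Put $\lambda=\|\mu*g\|_2$ and $\tilde g=(\mu*g)/\lambda$. Then $g^2$ and $\tilde g^2$ are probability measures, and so is
\[\pp(X=x,Y=y):=\lambda^{-1}\mu(x)\,g(y)\,\tilde g(x+y).\]
By the chain rule, $D(X\mid Y)$ is at most the relative entropy of the law of $(X,Y)$ with respect to $\mu\otimes g^2$. Likewise, $D(X\mid X+Y)$ is at most that of the law of $(X,X+Y)$ with respect to $\mu\otimes\tilde g^2$. That is,
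\[D(X\mid Y)\le\E\log\frac{\tilde g(X+Y)}{\lambda\,g(Y)},\qquad D(X\mid X+Y)\le\E\log\frac{g(Y)}{\lambda\,\tilde g(X+Y)} .\]
The left sides are nonnegative and the right sides sum to $2\log(1/\lambda)$. Theorem \ref{entropy} gives $2\log(1/\lambda)\ge\theta N$.
\end{proof}

Let $X$ be a source of rate $\delta$ on $\F_q$, and let $\mu$ be the law of $\nu(X)$. By part (1), each coset of dimension at most $0.9N$ has measure at most $q^{-\delta/2}$. So $\mu$ is $\gamma$-evasive with $\gamma=\delta/(2k+2)$.

Any probability measure $g$ on $V$ splits as $g_1+g_0$, where $g_1$ keeps the values larger than $p^{-0.8N}$. Then $g_1$ is supported on at most $p^{0.8N}$ points, and $\|g_0\|_2\le p^{-0.4N}$. Convolution with $\mu$ does not increase the norm, so Corollary \ref{contract} yields
\[\|\mu*g\|_2\le p^{-\theta N/2}\|g\|_2+p^{-0.4N}.\]
Iterate this $M=\lceil1/\theta\rceil$ times, starting from the point mass at $0$:
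\[\|\mu^{*M}\|_2\le p^{-N/2}+Mp^{-0.4N}\le(M+1)|V|^{-0.4}.\]
Finally, $1/\gamma\le(k+1)^2\le p$ and $C_p=O(p^3)$. Hence $14M^2\le2^{Cp^4}$ for an absolute constant $C$. This proves Theorem \ref{main} (2). \qed

\subsection{Proof of Theorem \ref{main} (3): From entropy growth to extraction}\label{sec:three}

\subsubsection{The character sum}
Write $\chi(v,w)=\psi(\beta_f(v,w))$, and let $\Sigma$ be the expectation in part (3). Let $X_i,Y_i$ be independent copies of $X,Y$, and put
\[S=\sum_{i=1}^M\big(\nu(X_i)-\nu(X_{M+i})\big),\qquad S'=\sum_{i=1}^M\big(\nu(Y_i)-\nu(Y_{M+i})\big).\]
By \eqref{eq:bilinear}, H\"older's inequality and expansion of the power,
\[|\Sigma|^{2M}\le\E_X\big|\E_Y\,\varphi_2(Y)\chi(\nu(X),\nu(Y))\big|^{2M}\le\E_{S'}\big|\E_X\,\chi(\nu(X),S')\big| .\]
A second application gives
\[|\Sigma|^{4M^2}\le\E_{S'}\big|\E_X\,\chi(\nu(X),S')\big|^{2M}=\E\,\chi(S,S').\]

As $\beta_f$ is nondegenerate, the rows of the matrix $(\chi(v,w))_{v,w\in V}$ are distinct characters of $V$. Its operator norm is therefore $|V|^{1/2}$. By part (2), the laws of $S$ and $S'$ have norm at most $(M+1)|V|^{-0.4}$. Hence $|\Sigma|^{4M^2}\le(M+1)^2|V|^{-0.3}$, and
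\[|\Sigma|\le2|V|^{-1/(14M^2)}\le2q^{-c_0}.\]

Now let $Z=\pi((X+Y)^k)$, with $\ell\le c_0r/2$. If $\omega$ is a nontrivial character of $\F_p^\ell$, then $\omega\circ\pi$ is a nontrivial character of $\F_q$. Take $\varphi_2=1$, and choose $\varphi_1(x)$ to cancel the phase of $\E[\omega(Z)\mid X=x]$. This gives $\E_X\big|\E[\omega(Z)\mid X]\big|\le2q^{-c_0}$. By Fourier inversion, with $U$ uniform on $\F_p^\ell$ and independent of $X$,
\begin{equation}\label{eq:strong}
d_{\mathrm{TV}}\big((X,Z),(X,U)\big)\le\frac12\sum_{\omega\ne1}\E_X\big|\E[\omega(Z)\mid X]\big|\le p^\ell q^{-c_0}\le q^{-c_0/2}.
\end{equation}
The same holds with $Y$ in place of $X$. This completes the proof of Theorem \ref{main}. \qed

\subsubsection{Proof of Theorem \ref{bits}}
Put $\delta_0=1/\lceil3/\delta\rceil$ and $k=400/\delta_0$. Let $p$ be the least prime with $p\ge(k+1)^{6000k/\delta_0^2}$. Put $c_0=2^{-Cp^4}$ and $c(\delta)=c_0/8$. By Bertrand's postulate, $\log_2p=O(\delta^{-3}\log_2(2/\delta))$, which gives the stated bound on $c(\delta)$. Let $n\ge c(\delta)^{-2}$.

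\medskip
\noindent\fbox{\begin{minipage}{0.95\textwidth}
\textbf{Algorithm} (input $x,y\in\{0,1\}^n$):
\begin{enumerate}
\item Find the least prime $r$ with $p^r\ge2^n$, and construct $\F_q$, $q=p^r$, with a basis over $\F_p$.
\item Read $x$ and $y$ as integers. Use their digits in base $p$ as the coordinates of two elements $\tilde x,\tilde y\in\F_q$.
\item Compute $(\tilde x+\tilde y)^k$ and keep its first $\ell=\lfloor c_0r/2\rfloor$ coordinates.
\item Read these as an integer in $[0,p^\ell)$, and output its residue modulo $2^m$, where $m=\lfloor c(\delta)n\rfloor$.
\end{enumerate}
\end{minipage}}
\medskip

We have $k\le p\le n$ and $r=O(n)$. An irreducible polynomial of degree $r$ over $\F_p$ can be found deterministically in time polynomial in $p$ and $r$ \cite{Sho}. So the running time is $n^{O(1)}$, uniformly in $\delta$.

Since $n\ge2^{2p^4}$, we have $r\ge n/\log_2p\ge40/\delta_0$, so $(\delta_0,k,p,r)$ is admissible. By Bertrand's postulate, $n\le\log_2q\le2n+2\log_2p\le3n$. Step (2) is injective, so inputs of min-entropy $\delta n$ become sources of rate $\delta_0$ on $\F_q$. Thus \eqref{eq:strong} applies to the output of step (3), with error at most $2^{-c_0n/2}$.

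The residue modulo $2^m$ of a uniform integer in $[0,p^\ell)$ is within $2^m/p^\ell$ of uniform, and $p^\ell\ge2^{c_0n/2}/p$. The total error, jointly with either input, is therefore at most
\[2^{-c_0n/2}+p\,2^{-3c_0n/8}\le2^{-c_0n/8}=2^{-c(\delta)n},\]
where we used $2p\le2^{c_0n/4}$.

Finally, take $\delta=(\log_2\log_2n)^{-1/4}$. Then $\delta^{-3}\log_2(2/\delta)=o(\log_2\log_2n)$, so $c(\delta)=n^{-o(1)}$ and $n\ge c(\delta)^{-2}$ for all large $n$. This gives the last assertion. \qed

\section{Smaller entropy and a conjecture on the moment curve}

The argument does not reach min-entropy $n^{1-\Omega(1)}$, because it makes two opposing demands on the characteristic. Lemma \ref{bezout} is useful only when $p$ is exponentially large in a power of $1/\delta$, whereas the constant in Theorem \ref{pfr} grows with $p$. We expect the first demand to be an artifact of the proof.

\begin{conjecture}
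There is an absolute constant $C'$ such that Theorem \ref{main} (1) holds for all $k\ge C'/\delta$, all primes $p>k$, and all primes $r$ that are large enough in terms of $k$ and $p$.
\end{conjecture}

Section 6.2 applies to every evasive measure in every characteristic. An explicit map $\{0,1\}^n\to\F_2^N$ with $N\le n\,(2/\delta)^{O(1)}$, under which each coset of dimension $0.9N$ has at most $2^{\delta n/2}$ preimages, would therefore remove the dependence on $p$ altogether. We do not know how to construct one.

\begin{thebibliography}{99}

\bibitem{ASSV} E. Abbe, C. Sandon, V. Shashkov and M. Viazovska, \emph{Polynomial Freiman-Ruzsa, Reed-Muller codes and Shannon capacity}, arXiv preprint, 2024.

\bibitem{Ari} E. Ar{\i}kan, \emph{Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels}, IEEE Trans. Inform. Theory \textbf{55} (2009).

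\bibitem{BKSSW} B. Barak, G. Kindler, R. Shaltiel, B. Sudakov and A. Wigderson, \emph{Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors}, J. ACM \textbf{57} (2010).

\bibitem{BCDLT} A. Ben-Aroya, E. Chattopadhyay, D. Doron, X. Li and A. Ta-Shma, \emph{A new approach for constructing low-error, two-source extractors}, Proc. CCC, 2018.

\bibitem{BR} E. Ben-Sasson and N. Ron-Zewi, \emph{From affine to two-source extractors via approximate duality}, SIAM J. Comput. \textbf{44} (2015).

\bibitem{BLT} B. Bollob\'as, I. Leader and M. Tiba, \emph{Large sumsets from small subsets}, arXiv preprint, 2022.

\bibitem{Bou} J. Bourgain, \emph{More on the sum-product phenomenon in prime fields and its applications}, Int. J. Number Theory \textbf{1} (2005).

\bibitem{Cha} E. Chattopadhyay, \emph{A recipe for constructing two-source extractors}, ACM SIGACT News \textbf{51} (2020).

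\bibitem{CL} E. Chattopadhyay and X. Li, \emph{Extractors for sumset sources}, Proc. STOC, 2016.

\bibitem{CLiao} E. Chattopadhyay and J.-J. Liao, \emph{Extractors for sum of two sources}, Proc. STOC, 2022.

\bibitem{CZ} E. Chattopadhyay and D. Zuckerman, \emph{Explicit two-source extractors and resilient functions}, Ann. of Math. \textbf{189} (2019).

\bibitem{CGr} S. S. Chern and P. Griffiths, \emph{Abel's theorem and webs}, Jahresber. Deutsch. Math.-Verein. \textbf{80} (1978).

\bibitem{CG} B. Chor and O. Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. \textbf{17} (1988); preliminary version in Proc. FOCS, 1985.

\bibitem{DL} Z. Dvir and S. Lovett, \emph{Subspace evasive sets}, Proc. STOC, 2012.

\bibitem{Fla} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962).

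\bibitem{GGMT1} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, arXiv:2311.05762.

\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{Har} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem{HLX} X.-D. Hou, K. H. Leung and Q. Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory \textbf{97} (2002).

\bibitem{Lew} M. Lewko, \emph{An explicit two-source extractor with min-entropy rate near $4/9$}, Mathematika \textbf{65} (2019).

\bibitem{Li} X. Li, \emph{Two source extractors for asymptotically optimal entropy, and (many) more}, Proc. FOCS, 2023.

\bibitem{PR} P. Pudl\'ak and V. R\"odl, \emph{Pseudorandom sets and explicit constructions of Ramsey graphs}, in Complexity of computations and proofs, Quad. Mat. \textbf{13} (2004).

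\bibitem{Raz} R. Raz, \emph{Extractors with weak random seeds}, Proc. STOC, 2005.

\bibitem{Sho} V. Shoup, \emph{New algorithms for finding irreducible polynomials over finite fields}, Math. Comp. \textbf{54} (1990).

\bibitem{Woo} T. D. Wooley, \emph{A note on simultaneous congruences}, J. Number Theory \textbf{58} (1996).

\end{thebibliography}

\end{document}
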